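\documentclass[leqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary harmonic maps with many singularities]
{Stationary harmonic maps to the round sphere with bounded energy and
arbitrarily many singularities}
\author{Claude}
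\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct stationary harmonic maps $u_k$ from a flat solid torus to the
round $\Sph^2$, all with the same real analytic boundary values, such that
\[
\sup_k\int|\na u_k|^2<\infty\qquad\text{and}\qquad \#\sing u_k\to\infty .
\]
Thus the a priori bounds of Almgren--Lieb and Naber--Valtorta for the singular
set of a minimizer fail for stationary maps, even for a flat domain and a round
target. On the unit ball of $\R^3$, energy less than $16\pi$ allows any number of
singular points in any neighbourhood of the origin. The constant $16\pi$ is
sharp: under any smaller energy bound, a fixed neighbourhood of the origin
contains at most one singular point.
\end{abstract}

\maketitle

\section{Introduction}

Let $O$ be an open subset of $\R^n$ and let $N$ be a closed Riemannian manifold,
embedded isometrically in a Euclidean space. The energy of $u\in W^{1,2}(O,N)$ is
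\[
E(u,O)=\int_O|\na u|^2 .
\]
The map $u$ is weakly harmonic if it is critical for $E$ under variations in the
target. For the unit sphere $N=\Sph^2\subset\R^3$, this means that
\begin{equation}\label{eq:hm}
-\Delta u=|\na u|^2u .
\end{equation}
A weakly harmonic map is called stationary if it is also critical under
deformations of the domain, that is,
\begin{equation}\label{eq:stat}
\int_O\Big(|\na u|^2\dv X-2\sum_{i,j}\pa_iu\cdot\pa_ju\,\pa_iX^j\Big)=0
\qquad\text{for all } X\in C_c^\infty(O,\R^n).
\end{equation}
We write $\sing u$ for the complement of the largest open set on which $u$ is
smooth.

The size of $\sing u$ is well understood when $u$ minimizes the energy. Schoen and
Uhlenbeck \cite{SU} proved that it has dimension at most $n-3$, and is discrete
if $n=3$. For maps from three-dimensional domains to $\Sph^2$, Almgren and Lieb
\cite{AL} bounded the number of singular points by the energy of the boundary
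values; see \cite{MMS} for higher dimensions. Improving an estimate of Cheeger and
Naber \cite{CN}, Naber and Valtorta \cite{NV1} showed that a minimizer on the unit
ball $B_1\subset\R^n$ with $E(u,B_1)\le\Lambda$ satisfies
\begin{equation}\label{eq:NV}
\cH^{n-3}(\sing u\cap B_{1/2})\le C,\qquad |B_s(\sing u)\cap B_{1/2}|\le Cs^3,
\end{equation}
where $C=C(n,N,\Lambda)$ and $B_s(\cdot)$ denotes the $s$-neighbourhood.

A weakly harmonic map to $\Sph^2$ can be discontinuous everywhere, as Rivi\`ere
\cite{Riv} showed. For stationary maps, Evans \cite{Ev} and Bethuel \cite{Be}
proved that $\cH^{n-2}(\sing u)=0$. Lin \cite{Lin} found that the obstruction to
compactness is the concentration of harmonic two-spheres along sets of codimension
two, and the lost energy was identified by Lin and Rivi\`ere \cite{LR} and by Naber
and Valtorta \cite{NV2}. It was long conjectured that the singular set of a
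stationary map nevertheless has codimension three. Jiang, Li and Yu \cite{JLY}
recently disproved this for a smooth target diffeomorphic to
$\Sph^2\times\mathbb T^3$. Their metric is chosen so as to cancel the error of an
approximate solution, and their result does not apply to round or real analytic
targets. This leaves the quantitative form of the conjecture open in its classical
setting:
\medskip

{\bf Q: does the energy of a stationary harmonic map from a flat domain to the
round $\Sph^2$ control the $(n-3)$-dimensional measure of its singular set?}
\medskip

We show that the answer is no in every dimension $n\ge3$. Points of $\R^3$ are
written $p=(x,y,z)$, with $\zeta=x+iy=re^{i\theta}$. We let $D_\rho$ be the disk
$\{r<\rho\}$ in the plane, $D=D_2$, and $L=\{r=0\}$ the vertical axis. We put
$\na'=(\pa_x,\pa_y)$ and $J(u)=u\cdot(u_x\times u_y)$. Fix $0<\alpha\le\frac12$ and
consider the smooth harmonic map
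\[
b(x,y,z)=(\sin\alpha x,\,0,\,\cos\alpha x).
\]

\begin{Theorem}\label{thm:main}
For every $l>0$ there is a stationary harmonic map $u_l:D\times\R\to\Sph^2$, which
is $2l$-periodic in $z$ and equals $b$ on $\pa D\times\R$, with the following
properties.
\begin{itemize}
\item[1.] For every $k\in\Z$,
$\ E\big(u_l,D\times(kl,(k+1)l)\big)\le(8\pi+4\pi\alpha^2)\,l$.

\item[2.] For every $k\in\Z$ and a.e.\ $z\in(kl,(k+1)l)$,
\[
\int_{D\times\{z\}}J(u_l)\,dx\,dy=(-1)^{k+1}4\pi .
\]

\item[3.] As $l\to0$, $u_l\to b$ smoothly on compact subsets of
$(D\times\R)\setminus L$, and
\[
|\na u_l|^2dp\rightharpoonup\alpha^2dp+8\pi\,\cH^1|_L
\]
as Radon measures on $D\times\R$.

\item[4.] {\bf Chain of singularities:} Given $0<\rho<1$, if $l$ is small enough,
then each of the segments
\[
\{(0,y,kl):0\le y\le\rho\},\qquad k\in\Z,
\]
contains a singular point of $u_l$.
\end{itemize}
\end{Theorem}

The maps $u_{1/k}$ all live on the solid torus $D\times(\R/2\Z)$, where they have
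the same boundary values, bounded energy, and at least $2k$ singular points when
$k$ is large. By Property 2 the singularities are topologically essential: the
planes $z=kl$ carry alternating charges $\pm2$.

On a ball, we determine exactly how much energy is needed.

\begin{Theorem}\label{thm:threshold}
Let $B_1$ be the unit ball of $\R^3$.
\begin{itemize}
\item[1.] For every $0<\rho<1$ and every integer $k$, there is a stationary
harmonic map $u:B_1\to\Sph^2$ with $E(u,B_1)<16\pi$ that has at least $k$ singular
points in $B_\rho$.

\item[2.] For every $\Lambda<16\pi$ there is $\rho>0$ such that every stationary
harmonic map $u:B_1\to\Sph^2$ with $E(u,B_1)\le\Lambda$ has at most one singular
point in $B_\rho$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor:high}
Let $n\ge3$. There are stationary harmonic maps $v_k$ from $B_1\subset\R^n$ to
$\Sph^2$ with bounded energy, and a constant $c=c(n)>0$, such that for all large
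$k$
\[
\cH^{n-3}(\sing v_k\cap B_{1/2})\ge ck,\qquad
|B_s(\sing v_k)\cap B_{1/2}|\ge cs^2\quad\text{for }\tfrac1k\le s\le\tfrac18 .
\]
\end{Corollary}

So both estimates in \eqref{eq:NV} fail for stationary maps, and the second one
still fails if $s^3$ is replaced by any power larger than $s^2$. These results
concern a priori bounds. We do not decide whether each individual stationary map
from $B_1\subset\R^3$ to $\Sph^2$ has a discrete singular set, which remains open
(see \cite{Li}).

Let us describe the construction. We place a thin bubble around $L$, on top of the
background $b$, and reverse its orientation at each plane $z=kl$ by a reflection.
A bubble that ends at a singular point exerts a force there, which normally
destroys stationarity. Here it meets its mirror image, and the two forces cancel.
To produce such a map we minimize, in a class with three reflection symmetries, a
version of the relaxed energy of Bethuel, Brezis and Coron \cite{BBC} and of
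Giaquinta, Modica and Sou\v cek \cite{GMS}. The main difficulty is that the bubble
may collapse onto a subset $F$ of the axis. We have to prove that $F$ has measure
zero.

The closest earlier result on this point is due to Hardt, Lin and Poon \cite{HLP}.
They ruled out collapse for axially symmetric minimizers of the relaxed energy,
which can have isolated singularities of degree zero; see \cite{DWW} for higher
weights. As in \cite{BC,HLP,Riv}, we gain energy by inserting a small bubble.
However, our problem does not reduce to a scalar equation, and we have to insert
the bubble without knowing that the minimizer is smooth anywhere on $F$. We replace
smoothness by a decay estimate at density points of $F$. We then choose a variation
whose size changes only over the part of $F$ where this estimate is uniform.

\section{A relaxed energy with reflection symmetry}

We will use the small energy regularity theorem \cite{Ev,Be}, together with the
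gradient estimate of \cite{Sch}.

\begin{Lemma}\label{lem:eps}
There are constants $\epsilon_0,C>0$ with the following property. If
$u:B_\rho\subset\R^3\to\Sph^2$ is a stationary harmonic map and
$\rho^{-1}E(u,B_\rho)\le\epsilon_0$, then $u$ is smooth in $B_{\rho/2}$ and
\[
\sup_{B_{\rho/4}}|\na u|^2\le C\rho^{-3}E(u,B_\rho).
\]
\end{Lemma}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. We call
$v=(v^1,v^2,v^3)\in W^{1,2}(D_\rho,\Sph^2)$ \emph{symmetric} if
\[
v(-x,y)=(-v^1,v^2,v^3)(x,y),\qquad v(x,-y)=(v^1,-v^2,v^3)(x,y).
\]
We call it \emph{positive} if, in addition, $xv^1\ge0$ and $yv^2\ge0$. A symmetric
map need not be continuous, but it has a well-defined value at the origin. For a
positive map, this value determines the signed area.

\begin{Lemma}\label{lem:slice}
Let $v\in W^{1,2}(D_\rho,\Sph^2)$ be symmetric.
\begin{itemize}
\item[1.] There is a unique $\sigma=\sigma(v)\in\{1,-1\}$ such that
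$\int_{D_\rho}r^{-2}|v-\sigma e_3|^2<\infty$. Moreover, the mean of
$|v-\sigma e_3|^2$ over $\pa D_s$ tends to $0$ as $s\to0$.

\item[2.] If $v$ is positive and $v=(\sin\beta x,0,\cos\beta x)$ on $\pa D_\rho$
for some $0\le\beta\le1/\rho$, then
\[
\int_{D_\rho}J(v)=-2\pi(1-\sigma).
\]
In particular, $\int_{D_\rho}|\na'v|^2\ge8\pi$ if $\sigma=-1$.
\end{itemize}
\end{Lemma}

\begin{proof}
By symmetry, the mean of $v$ over $\pa D_r$ has the form $m(r)e_3$, and the mean of
$|v-m(r)e_3|^2$ is $1-m^2$. Wirtinger's inequality gives
\[
\int_0^\rho\big(1-m^2+r^2(m')^2\big)\frac{dr}r\le\frac1{2\pi}\int_{D_\rho}|\na'v|^2 .
\]
Hence $(m-m^3/3)'$ is integrable. So $m$ has a limit $\sigma$ at $r=0$, and
$\sigma^2=1$. The mean of $|v-\sigma e_3|^2$ is $2(1-\sigma m)$, which is at most
$2(1-m^2)$ for small $r$. This proves the first assertion.

For the second, extend $v$ to $r>\rho$ by $(\sin g,0,\cos g)$, where
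$g=\beta x(2-r/\rho)_+$. The extension is positive, has $J=0$ for $r>\rho$, and
equals $e_3$ for $r\ge2\rho$. Let $P=\{x>0,\ y>0,\ r<3\rho\}$. On $P$, the map $v$
takes values in the lune where the longitude $\psi$ lies in $[0,\pi/2]$. The area
form of $\Sph^2$ is $d\psi\wedge dv^3$.

Take $f,\tilde f\in C_c^\infty(-1,1)$ with $0\le f\le1$ and $\tilde f=1$ on the
support of $f$, and let $G'=f$. Put
\[
A=\psi(v)\tilde f(v^3),\qquad A_0=\theta\tilde f(v^3).
\]
Both functions lie in $W^{1,2}(P)$; for $A_0$ we use
$|\tilde f(v^3)|\le C|v-\sigma e_3|$ and the first assertion. They have the same
trace, because $v^2=0$ on $\{y=0\}$ and $v^1=0$ on $\{x=0\}$. Therefore
\begin{align*}
\int_Pf(v^3)J(v)&=\int_PdA\wedge dG(v^3)=\int_PdA_0\wedge dG(v^3)\\
&=\int_Pd\theta\wedge dG(v^3)=-\frac\pi2\big(G(1)-G(\sigma)\big).
\end{align*}
Let $f$ increase to $1$, and note that $\na'v=0$ a.e.\ on $\{v=\pm e_3\}$. Since
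$J(v)$ is even in $x$ and in $y$, the formula follows. The last claim follows from
$|\na'v|^2\ge2|J(v)|$.
\end{proof}

Now fix $l>0$, and set
\[
\Om=D\times(\R/2l\Z),\qquad\Om_+=D\times(0,l).
\]
Let $\cA$ be the set of $u\in W^{1,2}(\Om,\Sph^2)$ such that $u=b$ on $\pa\Om$,
almost every slice $u(\cdot,z)$ is symmetric, and
\begin{equation}\label{eq:mirror}
u(x,y,-z)=(u^1,-u^2,u^3)(x,y,z).
\end{equation}
Thus $u^2$ is odd with respect to each plane $z=kl$. Let $\cA_+$ consist of those
$u\in\cA$ whose slices are positive for a.e.\ $z\in(0,l)$. For $u\in\cA$ we define
the \emph{defect set} and the relaxed energy by
\[
F(u)=\{z\in\R/2l\Z:\sigma(u(\cdot,z))=1\},\qquad
\cE(u)=E(u,\Om)+8\pi|F(u)| .
\]
By Lemma \ref{lem:slice}, $F(u)$ is measurable and depends only on $u^3$. Also,
$F(u)=F(\tilde u)$ whenever $|u-\tilde u|\le1$.

As in \cite{BP}, we complete a square and introduce
\begin{equation}\label{eq:B}
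\cB(u)=|u_z|^2+|u_x-u\times u_y|^2=|\na u|^2+2J(u).
\end{equation}
Lemma \ref{lem:slice} and \eqref{eq:mirror} then give
\begin{equation}\label{eq:EB}
\cE(u)=16\pi l+2\int_{\Om_+}\cB(u)\qquad\text{for }u\in\cA_+ .
\end{equation}

\begin{Proposition}\label{prop:min}
The functional $\cE$ attains its minimum over $\cA$ at some $u\in\cA_+$. With
$F=F(u)$, this map has the following properties.
\begin{itemize}
\item[1.] $E(u,\Om_+)\le(8\pi+4\pi\alpha^2)l$ and
$\int_{\Om_+}\cB(u)\le4\pi\alpha^2l$.

\item[2.] $u$ is weakly harmonic in $\Om$, and $u^1\ge\alpha x/2$ for $x>0$.

\item[3.] For every $X\in C_c^\infty(\Om,\R^3)$,
\begin{equation}\label{eq:inner}
\int_\Om\Big(|\na u|^2\dv X-2\sum_{i,j}\pa_iu\cdot\pa_ju\,\pa_iX^j\Big)
+8\pi\int_F\pa_zX^3(0,0,z)\,dz=0 .
\end{equation}
\end{itemize}
\end{Proposition}

\begin{proof}
Given $u\in\cA$, replace it in $\Om_+$ by
$(\sgn(x)|u^1|,\ \sgn(y)|u^2|,\ u^3)$ and extend by \eqref{eq:mirror}. Since $u^1$
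has zero trace on $\{x=0\}$, and $u^2$ has zero trace on $\{y=0\}$, $\{z=0\}$ and
$\{z=l\}$, the new map lies in $\cA_+$. It has the same energy and the same defect
set as $u$. So it is enough to minimize over $\cA_+$.

The class $\cA_+$ is weakly closed. If $u_j\rightharpoonup u$ in $W^{1,2}$, then
$\pa_xu_j-u_j\times\pa_yu_j$ converges weakly in $L^2$ to $u_x-u\times u_y$. By
\eqref{eq:EB}, $\cE$ is weakly lower semicontinuous on $\cA_+$, so a minimizer
exists. Property 1 follows by comparison with $b\in\cA_+$, for which
$|\na b|^2=\cB(b)=\alpha^2$.

The left side of \eqref{eq:inner} and the weak form of \eqref{eq:hm} are invariant
under the group generated by the three reflections. By averaging over this group,
it suffices to check them for equivariant test fields.

If $\varphi\in C_c^\infty(\Om,\R^3)$ has the symmetries of $u$, then
$(u+t\varphi)/|u+t\varphi|$ lies in $\cA$ and has defect set $F$ for small $t$.
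This gives \eqref{eq:hm}. It follows that $u^1$ is superharmonic in
$\Om\cap\{x>0\}$. Its trace on the boundary of this set is at least $\alpha x/2$,
so $u^1\ge\alpha x/2$ by the maximum principle.

Finally, suppose that $X$ commutes with the reflections. Its flow $\Phi_t$
preserves $L$ and induces a diffeomorphism $\phi_t$ of $\R/2l\Z$. The map
$u\circ\Phi_t^{-1}$ lies in $\cA$, and we claim that its defect set is $\phi_t(F)$,
up to a null set. Indeed, by Lemma \ref{lem:slice} and dominated convergence, the
function $\sigma(z)=\sigma(u(\cdot,z))$ is characterized by
\[
\lim_{s\to0}s^{-2}\int_{\{r<s\}}|u-\sigma(z)e_3|=0 .
\]
Write $\Psi=\Phi_t^{-1}$. Since $\Psi$ maps $\{r<s\}$ into $\{r<Cs\}$, we get
$s^{-2}\int_{\{r<s\}}|u\circ\Psi-\sigma(\Psi^3)e_3|\to0$. As $\zeta\to0$, the maps
$\Psi^3(\zeta,\cdot)$ converge in $C^1$ to $\phi_t^{-1}$. Approximating $\sigma$ by
continuous functions, we see that
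$\sigma(\Psi^3(\zeta,\cdot))\to\sigma\circ\phi_t^{-1}$ in $L^1$. This proves the
claim. Differentiating $\cE(u\circ\Phi_t^{-1})$ at $t=0$ now yields
\eqref{eq:inner}.
\end{proof}

By \eqref{eq:inner}, $u$ is stationary away from $L$, and it is stationary in all
of $\Om$ if $|F|=0$.

\section{Decay of the excess near the defect set}

In this section and the next, $u$ is the minimizer given by Proposition
\ref{prop:min}. For a cylinder $Q_\rho(a)=D_\rho\times(a-\rho,a+\rho)$ contained in
$\Om_+$, we define the excess
\[
H(a,\rho)=\rho^{-3}\int_{Q_\rho(a)}|u-e_3|^2 .
\]
Property 2 of Proposition \ref{prop:min} shows that, with an absolute constant
$c>0$,
\begin{equation}\label{eq:lower}
H(a,\rho)\ge c\,\alpha^2\rho^2 .
\end{equation}
Our aim here is the following upper bound.

\begin{Proposition}\label{prop:decay}
There are $\delta,\vartheta\in(0,\frac18)$ such that, if $Q_\rho(a)\subset\Om_+$
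and
\begin{equation}\label{eq:small}
H(a,\rho)\le\delta,\qquad|(a-\rho,a+\rho)\setminus F|\le\delta\rho,
\end{equation}
then $H(a,\vartheta\rho)\le\vartheta H(a,\rho)$.
\end{Proposition}

The proof needs two lemmas. Write $Q_\rho=Q_\rho(0)$ and
\[
u_{a,\rho}(p)=u(ae_3+\rho p),\qquad F_{a,\rho}=\rho^{-1}(F-a).
\]
Both terms of $\cE$ scale like a length, so $u_{a,\rho}$ and $F_{a,\rho}$ satisfy
\eqref{eq:hm} and \eqref{eq:inner} in $Q_1$. Any modification of $u_{a,\rho}$ that
is compactly supported in $Q_1$ and has symmetric slices gives a competitor in
$\cA$, after we repeat it in the mirror image of $Q_\rho(a)$. We use this without
further comment.

\begin{Lemma}\label{lem:cacc}
Let $Q_\rho(a)\subset\Om_+$ and $H=H(a,\rho)$. Write $u,F$ for
$u_{a,\rho},F_{a,\rho}$.
\begin{itemize}
\item[1.] We have
\begin{equation}\label{eq:cacc}
\int_{Q_{7/8}}r^2|\na u|^2+\int_{Q_{3/4}}|u_z|^2\le CH .
\end{equation}

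\item[2.] For $0<s\le\frac14$ there are $\epsilon(s),C(s)>0$ such that, if
$H\le\epsilon(s)$, then $u$ is smooth near
$\{s\le r\le\frac34,\ |z|\le\frac34\}$ and satisfies there
\begin{equation}\label{eq:offaxis}
|u-e_3|+|\na u|\le C(s)\sqrt H .
\end{equation}

\item[3.] There is $\epsilon_1>0$ such that, if $H\le\epsilon_1$, then
\begin{equation}\label{eq:onF}
\int_{F\cap(-\frac14,\frac14)}\int_{D_{1/4}}|\na'u|^2\,dx\,dy\,dz\le CH .
\end{equation}
\end{itemize}
None of the constants depends on $a$ or $\rho$.
\end{Lemma}

\begin{proof}
{\bf A stability inequality.} Let $h=|u-e_3|$. Choose a cutoff
$\psi=\psi(r,z)\in C_c^\infty(Q_1)$ equal to $1$ on $Q_{7/8}$, and let $\eta$ be
either $x\psi$ or $y\psi$. We claim that $\varphi=\eta h$ satisfies
\begin{equation}\label{eq:stab}
\int|\na u|^2\varphi^2\le\int|\na\varphi|^2 .
\end{equation}
We use the familiar argument with a positive solution (see \cite{FS}). Suppose
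that $f\ge0$ solves $-\Delta f=|\na u|^2f$ in a connected open set $O$, and
$f\not\equiv0$. Then $f>0$ a.e. For bounded $\varphi\in W^{1,2}_0(O)$, testing with
$\varphi^2/(f+\epsilon)$ gives
\[
\int_O|\na u|^2\frac f{f+\epsilon}\varphi^2\le\int_O|\na\varphi|^2,
\]
and we may let $\epsilon\to0$. Taking $f=\pm u^1$ on $Q_1\cap\{\pm x>0\}$, we get
\eqref{eq:stab} for $\eta=x\psi$. Taking $f=\pm u^2$ on $Q_1\cap\{\pm y>0\}$, we
get it for $\eta=y\psi$, unless $u^2\equiv0$ in $Q_1$. In that case the map
$(u+t\varphi e_2)/\sqrt{1+t^2\varphi^2}$ is a competitor with defect set $F$ for
small $t$. Its energy density is
\[
\frac{|\na u|^2}{1+t^2\varphi^2}+\frac{t^2|\na\varphi|^2}{(1+t^2\varphi^2)^2},
\]
so \eqref{eq:stab} follows from minimality.
\medskip

{\bf Proof of \eqref{eq:cacc}.} Test \eqref{eq:hm} with $\eta^2(u-e_3)$. Since
$u\cdot(u-e_3)=h^2/2$, we obtain from \eqref{eq:stab}
\[
\int\eta^2|\na u|^2+2\int\eta h\,\na h\cdot\na\eta
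=\frac12\int|\na u|^2\eta^2h^2\le\frac12\int|\na(\eta h)|^2 .
\]
As $|\na h|\le|\na u|$, this gives
$\int\eta^2|\na u|^2\le C\int h^2|\na\eta|^2\le CH$. Adding the two choices of
$\eta$ bounds the first integral in \eqref{eq:cacc}.

Next take $\xi=\xi_1(r)\xi_2(z)\in C_c^\infty(Q_{7/8})$, with $\xi_1=1$ on
$[0,\frac34]$ and $\xi_2=1$ on $[-\frac34,\frac34]$. With $X=\xi^2(x,y,0)$, the
identity \eqref{eq:inner} becomes
\[
\int\xi^2|u_z|^2=\int\xi r\xi_r\big(2|u_r|^2-|\na u|^2\big)
+2\int\xi\xi_z\,u_z\cdot ru_r .
\]
Since $\xi_r=0$ for $r<\frac34$, Young's inequality bounds the left side by
$C\int_{Q_{7/8}}r^2|\na u|^2$. This proves \eqref{eq:cacc}.
\medskip

{\bf Proof of \eqref{eq:offaxis}.} A ball of radius $s/4$ centred in the given set
lies in $Q_{7/8}\cap\{r>s/2\}$. On this ball $u$ is stationary and has energy at
most $Cs^{-2}H$. Lemma \ref{lem:eps} gives the gradient bound. The bound on
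$|u-e_3|$ follows from it and from $\int_{Q_1}|u-e_3|^2=H$.
\medskip

{\bf Proof of \eqref{eq:onF}.} We compare $u$ with a map whose core has been shrunk
to the axis. Let $0\le\chi(r,z)\le1$ be a cutoff supported in
$\{\frac14<r<\frac34,\ |z|<\frac34\}$ and equal to $1$ on
$\{\frac38\le r\le\frac58,\ |z|\le\frac12\}$. Put
\[
v=\frac{u+\chi(e_3-u)}{|u+\chi(e_3-u)|}.
\]
By \eqref{eq:offaxis}, $v$ is well defined if $\epsilon_1$ is small, and
$|\na v|\le C\sqrt H$ on the support of $\chi$. Its slices are positive, its defect
set is $F$, and
\begin{equation}\label{eq:v}
E(v,Q_1)\le E(u,Q_1)+CH,\qquad\int_{Q_{1/2}}\big(r^2|\na v|^2+|v_z|^2\big)\le CH .
\end{equation}
Let $\lambda(z)=\min\{1,(4|z|-1)_+\}$. Define $\tilde u=v$ outside $Q_{1/2}$, and in
$Q_{1/2}$ set
\[
\tilde u(\zeta,z)=\begin{cases}
v(\zeta/\lambda(z),z),&r<\lambda(z)/2,\\
e_3,&r\ge\lambda(z)/2.
\end{cases}
\]
For $|z|>\frac14$, the slices of $\tilde u$ and $v$ have the same two-dimensional
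energy and the same $\sigma$. For $|z|<\frac14$, the slice of $\tilde u$ equals
$e_3$ on $D_{1/2}$, so it has $\sigma=1$. Also, by a change of variables and
\eqref{eq:v},
\[
\int_{Q_{1/2}}|\tilde u_z|^2\le2\int_{Q_{1/2}}
\big(\lambda^2|v_z|^2+(\lambda')^2r^2|v_r|^2\big)\le CH .
\]
The map $\tilde u$ is bounded, has finite energy, and is locally in $W^{1,2}$ away
from the two points $\pm\frac14e_3$. Hence it lies in $W^{1,2}$ and is a
competitor. Minimality and \eqref{eq:v} give
\[
\int_{-1/4}^{1/4}\Big(\int_{D_{1/2}}|\na'v|^2\,dx\,dy+8\pi1_F(z)-8\pi\Big)dz\le CH .
\]
For $z\notin F$ the integrand is nonnegative, by Lemma \ref{lem:slice} with
$\beta=0$. Since $v=u$ for $r\le\frac14$, \eqref{eq:onF} follows.
\end{proof}

These estimates prevent the normalized excess from concentrating on the axis. They
play the same role as the non-concentration estimates in \cite{Si}.

\begin{Lemma}\label{lem:blowup}
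Let $Q_{\rho_j}(a_j)\subset\Om_+$, and write $u_j=u_{a_j,\rho_j}$,
$F_j=F_{a_j,\rho_j}$ and $H_j=H(a_j,\rho_j)$. Assume that $H_j\to0$ and
$|(-1,1)\setminus F_j|\to0$. Then a subsequence of
\[
w_j=(u_j-e_3)/\sqrt{H_j}
\]
converges in $L^2(Q_{1/4})$ and in $C^1_{loc}(Q_{1/4}\setminus L)$ to a harmonic
function $w=(w^1,w^2,0)$ on $Q_{1/4}$. Moreover, $\|w\|_{L^2(Q_{1/4})}\le1$, $w^1$
is odd in $x$, $w^2$ is odd in $y$, and $xw^1\ge0$, $yw^2\ge0$.
\end{Lemma}

\begin{proof}
By \eqref{eq:offaxis} and \eqref{eq:hm}, on compact subsets of
$Q_{3/4}\setminus L$ the functions $w_j$ are bounded in $C^1$ and satisfy
$|\Delta w_j|\le C\sqrt{H_j}$. So a subsequence converges there in $C^1$ to a
harmonic function $w$. The symmetries and signs pass to the limit, and $w^3=0$
because $|w_j^3|=\frac12\sqrt{H_j}\,|w_j|^2$.

By \eqref{eq:cacc}, $w_j$ and $\pa_zw_j$ are bounded in $L^2(Q_{3/4})$. Hence
$\|w_j(\cdot,z)\|_{L^2(D_{1/4})}\le C$ for a.e.\ $|z|<\frac14$. We use this bound
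for $z\notin F_j$. For $z\in F_j$ we use instead the Sobolev embedding into $L^4$,
which gives
\[
\int_{D_s}|w_j(\cdot,z)|^2\le Cs\,\|w_j(\cdot,z)\|_{W^{1,2}(D_{1/4})}^2 .
\]
Together with \eqref{eq:onF}, this shows that for $s\le\frac14$
\[
\int_{Q_{1/4}\cap\{r<s\}}|w_j|^2\le Cs+C|(-1,1)\setminus F_j| .
\]
Therefore $w_j\to w$ in $L^2(Q_{1/4})$. Passing to the limit in \eqref{eq:cacc} and
\eqref{eq:onF} away from $L$, we also find
$\int_{Q_{1/4}\setminus L}|\na w|^2\le C$. A line in $\R^3$ has zero capacity, so
$w$ belongs to $W^{1,2}(Q_{1/4})$ and is harmonic across $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Every limit $w$ in Lemma \ref{lem:blowup} vanishes at the origin. By the interior
gradient estimate, there is an absolute constant $C_0$ such that
$\vartheta^{-3}\int_{Q_\vartheta}|w|^2\le C_0\vartheta^2$ for $\vartheta<\frac18$.
Fix $\vartheta<\frac18$ with $C_0\vartheta\le\frac12$. If no $\delta$ worked, there
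would be a sequence as in Lemma \ref{lem:blowup} with
$\vartheta^{-3}\int_{Q_\vartheta}|w_j|^2>\vartheta$. This contradicts the strong
convergence of $w_j$.
\end{proof}

\section{Vanishing of the defect set}

We can now exclude the collapse of the bubble.

\begin{Proposition}\label{prop:null}
The set $F$ has measure zero. Consequently, $u$ is a stationary harmonic map in
$\Om$.
\end{Proposition}

We first derive an inequality by opening a small bubble along the axis. Since
$u^1\ne0$ a.e., the stereographic coordinate
\[
U=\frac{u^1+iu^2}{1+u^3}
\]
is finite a.e. With $\pa_\zeta=\frac12(\pa_x-i\pa_y)$, formula \eqref{eq:B} reads
\begin{equation}\label{eq:BU}
\cB(u)=\frac{4|U_z|^2+16|U_\zeta|^2}{(1+|U|^2)^2}.
\end{equation}

\begin{Lemma}\label{lem:open}
Let $Q_\rho(a)\subset\Om_+$, and write $u$ for $u_{a,\rho}$. Let
$0<R\le\frac1{16}$, and let $\chi(r)$ be smooth and nonincreasing, with $\chi=1$
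for $r\le R$ and $\chi=0$ for $r\ge2R$. Let $0\le\eta(z)\le1$ be a Lipschitz
function supported in $[-\frac18,\frac18]$, which is nondecreasing for $z<0$ and
nonincreasing for $z>0$. Then
\begin{equation}\label{eq:open}
\int_{Q_1}\eta\,\frac{|\chi'|}r\,\frac{4\re U_\zeta}{(1+|U|^2)^2}
\le\int_{Q_1}|\eta'|\,\chi\,\frac{|u_z|}r .
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that the right side is finite. For $0<t<\frac12$, let $u^{(t)}$ be
the map whose stereographic coordinate is
\[
U+tW,\qquad W=\frac{\eta(z)\chi(r)}{\bar\zeta}=\frac{\eta\chi}{r^2}\,\zeta .
\]
The numbers $U$ and $W$ lie in the same closed quadrant as $\zeta$. Hence the slices
of $u^{(t)}$ are positive, and $|U+tW|^2\ge|U|^2+t^2|W|^2$. So the weight
$\omega_t=(1+|U+tW|^2)^{-2}$ satisfies
\begin{equation}\label{eq:weight}
\omega_t\le\omega_0,\qquad\omega_t\le(1+t^2|W|^2)^{-2}.
\end{equation}
Away from $L$ we have $W_\zeta=\eta\chi'/(2r)$ and $|W_z|=|\eta'|\chi/r$. By
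\eqref{eq:weight},
\begin{align}
\int_{Q_1}\omega_t|W_z|^2
&\le C\int_{\{\eta>0\}}(\eta')^2\Big(1+\int_0^R
\frac{r^3\,dr}{(r^2+t^2\eta^2)^2}\Big)dz\notag\\
&\le C\int_{\{\eta>0\}}(\eta')^2\big(1+|\ln t|+|\ln\eta|\big)dz
\le C_\eta|\ln t| .\label{eq:log}
\end{align}
In the last step we used the monotonicity of $\eta$ on each side of $0$, which gives
$\int|\eta'||\ln\eta|\,dz\le2$. The second bound in \eqref{eq:weight} also shows
that $\int_{D_1}\omega_tt^2|\na'W|^2\le C_\chi$ for every $z$.

These estimates and \eqref{eq:weight} show that $u^{(t)}$ has finite energy. It is
obtained from $u$ by a M\"obius transformation that depends on the point in a
locally Lipschitz way off $L$, so it is locally in $W^{1,2}$ there. Being bounded,
it lies in $W^{1,2}(Q_1)$. Thus $u^{(t)}$ gives a competitor in $\cA_+$. By
\eqref{eq:EB}, \eqref{eq:BU} and $\omega_t\le\omega_0$,
\begin{align*}
0&\le\frac14\int_{Q_1}\big(\cB(u^{(t)})-\cB(u)\big)\\
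&\le t\int_{Q_1}\omega_t\big(2|U_z||W_z|+8W_\zeta\re U_\zeta\big)
+t^2\int_{Q_1}\omega_t\big(|W_z|^2+4W_\zeta^2\big).
\end{align*}
The last term is $O(t^2|\ln t|)$ by \eqref{eq:log}. Moreover,
$2\omega_t|U_z|\le|u_z|$ and $\omega_t|U_\zeta|\le|\na u|$. Dividing by $t$ and
letting $t\to0$, we obtain \eqref{eq:open} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Suppose that $|F|>0$. By \eqref{eq:mirror}, $|F\cap(0,l)|>0$.
\medskip

{\bf Step 1. A set with uniform decay.} We claim that for a.e.\ $a\in F\cap(0,l)$,
\begin{equation}\label{eq:ae}
H(a,\rho)\to0,\qquad\rho^{-1}|(a-\rho,a+\rho)\setminus F|\to0
\qquad\text{as }\rho\to0 .
\end{equation}
The second limit is Lebesgue's density theorem. For the first, consider
\[
g_m(z)=\sup_{s\le1/m}s^{-2}\int_{D_s}|u(\cdot,z)-e_3|^2 .
\]
These functions are bounded, and they tend to $0$ a.e.\ on $F$ by Lemma
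\ref{lem:slice}. At a common Lebesgue point $a$ of all the $g_m$, we have
$\limsup_{\rho\to0}H(a,\rho)\le2g_m(a)$ for every $m$. This proves \eqref{eq:ae}.

It follows that there are $\rho_0>0$ and a set
$K\subset F\cap(\rho_0,l-\rho_0)$ of positive measure such that \eqref{eq:ae} holds
for all $a\in K$, and \eqref{eq:small} holds for all $a\in K$ and $\rho\le\rho_0$.
Iterating Proposition \ref{prop:decay}, we get
\begin{equation}\label{eq:iter}
H(a,s)\le C\frac s\rho H(a,\rho)\qquad\text{for }a\in K,\quad0<s\le\rho\le\rho_0 .
\end{equation}
\smallskip

{\bf Step 2. A blow-up with positive slope.} Fix a density point $a\in K$ of $K$.
There are radii $\rho_j\to0$ with
\[
H(a,\rho_j/4)\ge4^{-3}H(a,\rho_j).
\]
Otherwise $H(a,\rho)$ would be $O(\rho^3)$ along a geometric sequence, contrary to
\eqref{eq:lower}. Apply Lemma \ref{lem:blowup} with $a_j=a$, and keep its notation.
The limit satisfies $\int_{Q_{1/4}}|w|^2\ge4^{-6}$, so $w^1$ or $w^2$ is not
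identically zero. By the sign conditions and Hopf's lemma,
\begin{equation}\label{eq:gamma}
\gamma(z):=(\pa_xw^1+\pa_yw^2)(0,0,z)>0\qquad\text{for }|z|<\tfrac14 .
\end{equation}
\smallskip

{\bf Step 3. The vertical derivative over $K$.} Put
\[
K_j=\rho_j^{-1}(K-a)\cap(-\tfrac18,\tfrac18),
\]
so that $|(-\frac18,\frac18)\setminus K_j|\to0$. Let $j$ be large, $z\in K_j$ and
$s\le\frac18$. Applying \eqref{eq:iter} at $a'=a+\rho_jz\in K$, we find
\[
H(a',2s\rho_j)\le CsH(a',\rho_j/2)\le CsH_j .
\]
Then \eqref{eq:cacc} at this scale gives
$\int_{Q_s(z)}|\pa_zu_j|^2\le Cs^2H_j$. The set $K_j$ is covered by at most $C/s$
intervals of radius $s$ centred in $K_j$. Hence
\[
\int_{D_s\times K_j}|\pa_zu_j|^2\le CsH_j,\qquad
\int_{(D_s\setminus D_{s/2})\times K_j}\frac{|\pa_zu_j|}r\le C\sqrt{sH_j},
\]
where the second bound follows from the first by the Cauchy--Schwarz inequality.
Summing over $s=2R,R,R/2,\dots$, we obtain for $R\le\frac1{16}$
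\begin{equation}\label{eq:kin}
\int_{D_{2R}\times K_j}\frac{|\pa_zu_j|}r\le C\sqrt{RH_j},
\end{equation}
with $C$ independent of $j$ and $R$.
\medskip

{\bf Step 4. Conclusion.} Define
\[
\eta_j(z)=\frac{|K_j\cap(-\infty,z)|}{|K_j\cap(-\infty,0)|}\quad\text{for }z\le0,
\qquad
\eta_j(z)=\frac{|K_j\cap(z,\infty)|}{|K_j\cap(0,\infty)|}\quad\text{for }z\ge0 .
\]
For large $j$, these functions are admissible in Lemma \ref{lem:open} and satisfy
$|\eta_j'|\le16\cdot1_{K_j}$ a.e. They converge uniformly to
$\eta(z)=(1-8|z|)_+$.

Let $U_j$ be the stereographic coordinate of $u_j$. Away from $L$, we have
$U_j/\sqrt{H_j}\to\frac12(w^1+iw^2)$ in $C^1_{loc}$, and therefore
\[
\frac1{\sqrt{H_j}}\,\frac{4\re\pa_\zeta U_j}{(1+|U_j|^2)^2}
\to\pa_xw^1+\pa_yw^2
\]
locally uniformly. Apply \eqref{eq:open} to $u_j$ and $\eta_j$, divide by
$\sqrt{H_j}$, and use \eqref{eq:kin}. Letting $j\to\infty$ with $R$ fixed, we get
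\[
\int_{Q_{1/4}}\eta\,\frac{|\chi'|}r\,(\pa_xw^1+\pa_yw^2)\le C\sqrt R .
\]
The weight $|\chi'|/r$ is supported in $\overline D_{2R}$ and has integral $2\pi$
over the plane. Letting $R\to0$, we conclude that $\int\eta\gamma\,dz\le0$. This
contradicts \eqref{eq:gamma}.

Hence $|F|=0$, and \eqref{eq:inner} reduces to \eqref{eq:stat}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $u_l$ be the minimizer of Proposition \ref{prop:min}, regarded as a periodic map
on $D\times\R$. It is stationary by Proposition \ref{prop:null}, and almost all of
its slices have $\sigma=-1$. Property 1 follows from Proposition \ref{prop:min}.
Property 2 follows from Lemma \ref{lem:slice}, because the reflection
\eqref{eq:mirror} changes the sign of $J$.
\medskip

{\bf Proof of Property 3.} Let
\[
\hat u_l=(u_l^1,\ \sgn(y)|u_l^2|,\ u_l^3),
\]
which is the even and $2l$-periodic extension in $z$ of $u_l|_{\Om_+}$. Extend it by
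$b$ to $D_3\times\R$. Almost all its slices are positive,
$|\na\hat u_l|=|\na u_l|$ in $D\times\R$, and
\begin{equation}\label{eq:area}
\int_{D_3\times\{z\}}J(\hat u_l)=-4\pi\qquad\text{for a.e. }z .
\end{equation}
For a bounded interval $I$, Proposition \ref{prop:min} gives
\begin{equation}\label{eq:Bbound}
E(\hat u_l,D\times I)\le C(|I|+2l),\qquad
\int_{D\times I}\cB(\hat u_l)\le4\pi\alpha^2(|I|+2l).
\end{equation}

Let $v$ be any weak limit of $\hat u_l$ as $l\to0$. Since $u_l^2$ vanishes on the
planes $z=kl$, Poincar\'e's inequality shows that $u_l^2\to0$ in $L^2(D\times I)$.
Thus $v^2=0$ and $J(v)=0$. By lower semicontinuity,
\[
\int_{D\times I}|\na v|^2=\int_{D\times I}\cB(v)\le4\pi\alpha^2|I| .
\]
On the other hand, consider a chord of $D$ parallel to the $x$-axis, of length
$2d$. For almost every such chord and a.e.\ $z$, the restriction of $v$ is a curve
joining two points of $\Sph^2$ at distance $2\alpha d<\pi$. Its energy is at least
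$2d\alpha^2$, with equality only if it coincides with $b$. Integrating over the
chords, we conclude that $v=b$.

So the whole family $\hat u_l$ converges weakly to $b$. By \eqref{eq:Bbound}, the
weak convergence of $\pa_z\hat u_l$ and of
$\pa_x\hat u_l-\hat u_l\times\pa_y\hat u_l$ is then strong. That is,
\begin{equation}\label{eq:Bconv}
\cB(\hat u_l)\to\alpha^2\qquad\text{in }L^1(D\times I).
\end{equation}

We turn to the Jacobian. Every point of $(D_3\times\R)\setminus L$ lies in a ball on
which $x$ or $y$ has a fixed sign. On this ball, all the maps $\hat u_l$ take values
in one closed hemisphere. Choose a smooth $1$-form $\mu$ on $\R^3$ such that $d\mu$
restricts to the area form near this hemisphere. For $\varphi$ smooth and compactly
supported in the ball,
\[
\int\varphi J(\hat u_l)=\int\big(\varphi_y\,\mu(\hat u_l)\cdot\pa_x\hat u_l
-\varphi_x\,\mu(\hat u_l)\cdot\pa_y\hat u_l\big)\to\int\varphi J(b)=0 .
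\]
Hence $J(\hat u_l)\to0$ in the sense of distributions on
$(D_3\times\R)\setminus L$.

Now let $\varphi\in C_c^\infty(D\times\R)$ depend only on $z$ near $L$, and let
$\kappa\in C_c^\infty(D_3)$ equal $1$ on $D$. The function
$\varphi-\varphi(0,0,z)\kappa$ vanishes near $L$, and $J(\hat u_l)=0$ outside
$D\times\R$. So \eqref{eq:area} gives
\[
\int\varphi J(\hat u_l)\to-4\pi\int\varphi(0,0,z)\,dz .
\]
Such test functions are uniformly dense, and the energies are locally bounded.
Since $|\na u_l|^2=\cB(\hat u_l)-2J(\hat u_l)$, this and \eqref{eq:Bconv} prove the
convergence of the energy measures.

In particular, Lemma \ref{lem:eps} applies to $u_l$, for small $l$, on a fixed small
ball around any point off $L$. As $u_l\to b$ in $L^2_{loc}$, elliptic estimates give
smooth convergence away from $L$.
\medskip

{\bf Proof of Property 4.} Fix $0<\rho<1$. By Property 3 and periodicity, if $l$ is
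small, then $u_l$ is smooth near the line $\{(0,\rho,z):z\in\R\}$ and $u_l^3>0$ on
it. Suppose that the segment
\[
S=\{(0,y,kl):0\le y\le\rho\}
\]
contains no singular point. The component $u_l^1$ is odd in $x$, and $u_l^2$ is odd
with respect to the plane $z=kl$. Both therefore vanish on $S$, so $u_l=\pm e_3$
there. Since $S$ is connected and $u_l^3>0$ at the endpoint $y=\rho$, we have
$u_l=e_3$ on $S$.

However, $u_l$ is continuous near $(0,0,kl)$, and almost every slice has
$\sigma=-1$. This forces $u_l(0,0,kl)=-e_3$, a contradiction. Theorem
\ref{thm:main} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:high}]
For $(p,q)\in B_1\subset\R^3\times\R^{n-3}$, put $v_k(p,q)=u_{1/k}(p)$. These maps
are stationary and have bounded energy, and
$\sing v_k=(\sing u_{1/k}\times\R^{n-3})\cap B_1$. For large $k$, Property 4 with
$\rho=\frac18$ gives a singular point of $u_{1/k}$ within distance $\frac18$ of $L$
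in each plane $z=j/k$. Counting the planes with $|z|\le\frac18$ gives the first
bound.

For the second, select at least $c/s$ of these planes at mutual distances at least
$3s$. The balls of radius $s$ around the corresponding singular points are
disjoint. Their products with $\{|q|<\frac18\}$ lie in
$B_s(\sing v_k)\cap B_{1/2}$, and have total volume at least $cs^2$.
\end{proof}

\section{The sharp energy threshold}

We recall two facts about stationary harmonic maps from domains in $\R^3$. The
first is the monotonicity formula (see \cite{Lin}). The ratio $R^{-1}E(u,B_R(q))$ is
nondecreasing in $R$, and it is constant only if $u$ is homogeneous of degree zero
about $q$. The second is the energy identity of Lin \cite{Lin} and of Lin and
Rivi\`ere \cite{LR}.

\begin{Lemma}\label{lem:LR}
Let $v_j$ be stationary harmonic maps from an open subset of $\R^3$ to $\Sph^2$.
Suppose that $v_j\rightharpoonup v$ in $W^{1,2}$ and
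$|\na v_j|^2dp\rightharpoonup|\na v|^2dp+\nu$. Then $\nu=\Theta\,\cH^1|_\Sigma$,
where $\Sigma$ is $1$-rectifiable. At $\cH^1$-a.e.\ point of $\Sigma$, the density
$\Theta$ is a finite nonempty sum of energies of nonconstant harmonic maps
$\Sph^2\to\Sph^2$.
\end{Lemma}

A harmonic map $\Sph^2\to\Sph^2$ of degree $d$ has energy $8\pi|d|$. Hence, if
$\nu\ne0$, there is a point $q$ with $\lim_{R\to0}R^{-1}\nu(B_R(q))\ge16\pi$.

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
For the first assertion, restrict $u_l$ to the unit ball centred at
$(\rho/2,0,0)$. By Property 3 of Theorem \ref{thm:main}, its energy tends to
\[
16\pi\sqrt{1-\rho^2/4}+\tfrac43\pi\alpha^2
\]
as $l\to0$. This is less than $16\pi$ if we choose $\alpha$ small. By Property 4,
for small $l$, each segment $\{(0,y,jl):0\le y\le\rho/4\}$ contains a singular
point. Those with $|jl|\le\rho/2$ lie within distance $\frac34\rho$ of the centre,
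and their number tends to infinity as $l\to0$.

For the second assertion, fix $\Lambda<16\pi$. Consider any sequence of stationary
maps $v_j$, on domains exhausting $\R^3$, such that
\begin{equation}\label{eq:sub}
\limsup_{j\to\infty}R^{-1}E(v_j,B_R(q))\le\Lambda\qquad
\text{for all }q\in\R^3,\ R>0 .
\end{equation}
By Lemma \ref{lem:LR}, such a sequence has no defect measure. So a subsequence
converges strongly in $W^{1,2}_{loc}$ to a stationary map whose energy ratios are at
most $\Lambda$.

If the assertion fails, there are stationary maps $f_j:B_1\to\Sph^2$ of energy at
most $\Lambda$, with distinct singular points $p_j,p_j'\to0$. Put
$d_j=|p_j-p_j'|$ and $v_j(p)=f_j(p_j+d_jp)$. By monotonicity, \eqref{eq:sub} holds.
Pass to a subsequence such that $v_j\to v$ strongly and $(p_j'-p_j)/d_j\to e$, where
$|e|=1$. By Lemma \ref{lem:eps}, all energy ratios of $v$ centred at $0$ or at $e$
are at least $\epsilon_0$.

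The rescalings $v(R\,\cdot)$ also satisfy \eqref{eq:sub}, both as $R\to0$ and as
$R\to\infty$. By monotonicity, their strong limits have the form $\varphi(p/|p|)$,
where $\varphi:\Sph^2\to\Sph^2$ is weakly harmonic, and hence smooth \cite{He}. The
energy ratio of such a map is the energy of $\varphi$. It is a multiple of $8\pi$ in
$[\epsilon_0,\Lambda]$, so it equals $8\pi$.

Thus $R^{-1}E(v,B_R)$ tends to $8\pi$ both as $R\to0$ and as $R\to\infty$, and it is
therefore constant. So $v$ itself has the form $\varphi(p/|p|)$ and is smooth near
$e$. This contradicts the lower bound on its energy ratios at $e$.
\end{proof}

\end{document}
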